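\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\hreg}{\mathfrak{h}_{\mathrm{reg}}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\Li}{\operatorname{Li}_2}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Dilogarithm identities for conformal weights]
{Dilogarithm identities for conformal weights,\\
quantum dimensions, and exponents of Y-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

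\begin{abstract}
We prove the dilogarithm conjecture of Kuniba and Nakanishi for every simple Lie algebra, every level, and every integrable highest weight. This extends the dilogarithm identity from the positive solution of the constant Y-system to all complex solutions, where it gives parafermion conformal weights. We also prove, in all types, the conjecture of Kirillov and Kuniba--Nakanishi--Suzuki on the positive solution and Mizuno's conjecture on the eigenvalues of the periodic time evolution. The proofs use the twisted Steinberg cross-section and an action functional for the Q-system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Inoue, Iyama, Keller, Kuniba, and Nakanishi \cite{I1,I2} proved two theorems on the restricted Y-systems of nonsimply laced type, following the simply laced results of \cite{Ke,N}. The systems are periodic, and the dilogarithm sum over the positive constant solution is the central charge of a parafermion conformal field theory. Three finer statements have been conjectured. We prove them here for all types and all levels.

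(1) Kuniba and Nakanishi \cite{KN} conjectured in 1992 a dilogarithm identity for each dominant weight $\Lambda$ of level $\ell$. It produces the conformal weights as well as the central charge, and the identity of \cite{I1,I2,N} belongs to $\Lambda=0$. Kirillov partially proved the conjecture for $\mathfrak{sl}_2$ \cite[Section 1.4]{Ki3} and evaluated related sums in type $A$ for multiples of $\rho$ \cite{Ki2}. It is still quoted as a conjecture in \cite{M2}. We prove it, including its assertion on singular weights, and we show that it covers every complex constant solution.

(2) Kirillov \cite{Ki1} and Kuniba, Nakanishi, and Suzuki \cite[Conjecture 14.2]{KNS} conjectured that the positive solution is given by quantum dimensions of Kirillov--Reshetikhin modules. This was proved by Lee for the classical types \cite{L} and by Gleitz for $E_6$ \cite{G}. Our proof includes $E_7$, $E_8$, $F_4$, and $G_2$.

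(3) By periodicity, the derivative of the time evolution at a constant solution has roots of unity as eigenvalues. Mizuno \cite{M1} conjectured a formula for them at the positive solution and proved it for $(A_1,\ell)$ and $(A_r,2)$. Takenaka \cite{T} proved it for $(B_r,2)$ and $(D_r,2)$. We prove it in general, at every complex constant solution.

Our method builds on two recent works. Francone and Leclerc \cite[Proposition 8]{FL} realized the Kirillov--Reshetikhin characters of simply laced type as minors on Steinberg's cross-section. Mizuno \cite{M2} related the Y-systems of all types to the twisted cross-section, and parametrized the fixed points of the rotation of a braid variety by the weights of level $\ell$. Theorem \ref{thm:all} is a counterpart of his parametrization in terms of characters. We extend the minors to the twisted case and deform them along the centralizer. The dilogarithm sum over a period of the deformed solution is constant and can be evaluated in a tropical limit, a strategy that goes back to \cite{FS,N}. The main new step is to show that the part of the period where the characters vanish contributes a constant independent of $\Lambda$ and $\ell$. This constant is then computed at level $0$.

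Section 2 states the results. Section 3 constructs the deformed solutions of the Q-system. The dilogarithm identities are proved in Section 4, the results on constant solutions in Section 5, and the formula for the exponents in Section 6.

\section{Main results}

\subsection{Restricted T, Y, and Q-systems}

Let $\mathfrak g$ be a complex simple Lie algebra of type $X_r$, with roots $\Phi$, simple roots $\alpha_a$ and fundamental weights $\Lambda_a$ ($a\in I$), highest root $\theta$, Weyl vector $\rho$, Weyl group $W$, and dual Coxeter number $h^\vee$. We identify the Cartan subalgebra $\h$ with its dual by the invariant bilinear form with $(\theta|\theta)=2$. Set
\[
t_a=\frac{2}{(\alpha_a|\alpha_a)},\quad t=\max_a t_a,\quad d_a=\frac{t}{t_a},\quad
\alpha_a^\vee=t_a\alpha_a,\quad \Lambda_a^\vee=t_a\Lambda_a,\quad C_{ab}=(\alpha_a^\vee|\alpha_b),
\]
and $d_\alpha=t(\alpha|\alpha)/2$ for $\alpha\in\Phi$. We write $a\sim b$ if $C_{ab}<0$. The weight, root, coweight, and coroot lattices are $\PP,\QQ,\PP^\vee,\QQ^\vee$. Fix an integer $\ell\ge1$, and put
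\begin{gather*}
N=\ell+h^\vee,\qquad \ell_a=t_a\ell,\qquad H_\ell=\{(a,m)\mid a\in I,\ 0<m<\ell_a\},\\
\PP_\ell=\{\Lambda\in\PP\mid \Lambda\text{ is dominant},\ (\Lambda|\theta)\le\ell\}.
\end{gather*}

\begin{definition}[see \cite{KNS,I2}]
The \emph{T-system} consists of the relations, for $u\in\frac1t\Z$,
\begin{align}\label{eq:T}
T^{(a)}_m(u-\tfrac1{t_a})T^{(a)}_m(u+\tfrac1{t_a})
=T^{(a)}_{m-1}(u)T^{(a)}_{m+1}(u)+\prod_{b\sim a}M^{ab}_m(u).
\end{align}
Here $M^{ab}_m(u)=T^{(b)}_{t_bm/t_a}(u)$ if $t_b\ge t_a$. If $t_b<t_a$ and $m=tn+j$ with $0\le j<t$, then
\[
M^{ab}_m(u)=\prod_{i=1}^{j}T^{(b)}_{n+1}\big(u+\tfrac{j+1-2i}{t}\big)\prod_{i=1}^{t-j}T^{(b)}_{n}\big(u+\tfrac{t-j+1-2i}{t}\big).
\]
Let $G(b,k,u';a,m,u)$ be the exponent of $T^{(b)}_k(u')$ in the last product of \eqref{eq:T}. The \emph{restricted Y-system} $\mathbb Y_\ell(X_r)$ consists of the relations
\begin{align}\label{eq:Y}
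Y^{(a)}_m(u-\tfrac1{t_a})Y^{(a)}_m(u+\tfrac1{t_a})
=\frac{\prod_{(b,k)\in H_\ell,\,u'}(1+Y^{(b)}_k(u'))^{G(a,m,u;b,k,u')}}
{(1+Y^{(a)}_{m-1}(u)^{-1})(1+Y^{(a)}_{m+1}(u)^{-1})}
\end{align}
for $(a,m)\in H_\ell$, where $Y^{(a)}_0(u)^{-1}=Y^{(a)}_{\ell_a}(u)^{-1}=0$. A \emph{constant solution} is a solution in $\C\setminus\{0,-1\}$ that does not depend on $u$.
\end{definition}

Omitting $u$ in \eqref{eq:T} gives the \emph{Q-system}
\begin{align}\label{eq:Q}
(Q^{(a)}_m)^2=Q^{(a)}_{m-1}Q^{(a)}_{m+1}+\prod_{b\sim a}\prod_{j=0}^{-C_{ab}-1}Q^{(b)}_{\lfloor (t_bm+j)/t_a\rfloor}.
\end{align}
For $m\ge0$ and $x\in\h$, let $\chi^{(a)}_m(x)$ be the value at $e^x$ of the $\mathfrak g$-character of the Kirillov--Reshetikhin module of highest weight $m\Lambda_a$. By \cite{Nj} and \cite[Theorem 3.3]{H}, these characters satisfy \eqref{eq:Q} for $m\ge1$, with $\chi^{(a)}_0=1$. Moreover, $e^{-m\Lambda_a}\chi^{(a)}_m$ is a polynomial in the $e^{-\alpha_b}$ with constant term $1$, and it converges as a formal power series as $m\to\infty$.

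For $z\in\h$ put $x_z=-2\pi\ii(z+\rho)/N$. We call $z$ \emph{nondegenerate} (`regular' in \cite{KN}) if $\chi^{(a)}_m(x_z)\neq0$ for all $a$ and $1\le m\le\ell_a$. In that case we set
\[
f^{(a)}_m(z)=1-\frac{\chi^{(a)}_{m-1}(x_z)\chi^{(a)}_{m+1}(x_z)}{\chi^{(a)}_m(x_z)^2}\in\C\setminus\{0,1\}\qquad((a,m)\in H_\ell).
\]

\subsection{Dilogarithm identities}

We take $-\pi<\operatorname{Im}\log\le\pi$ and the principal branch of $\Li$, whose value on $(1,\infty)$ is the limit from below. The Rogers dilogarithm is $L(f)=\Li(f)+\frac12\log f\log(1-f)$. Put
\[
K^{mk}_{ab}=(\alpha_a|\alpha_b)\Big(\min(t_bm,t_ak)-\frac{mk}{\ell}\Big),\qquad
\Delta^z_\lambda=\frac{(z|z+2\rho)}{2N}-\frac{(\lambda|\lambda)}{2\ell}.
\]
For $\Lambda\in\PP_\ell$ and $\lambda\in\Lambda+\QQ$, the numbers $\Delta^\Lambda_\lambda$ are the parafermion conformal weights modulo $\Z$.

\begin{definition}[{\cite[Eqs.~(12)--(14)]{KN}}]
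For nondegenerate $z$, write $f^{(a)}_m=f^{(a)}_m(z)$ and $v^{(a)}_m=\log(1-f^{(a)}_m)$. Define $c_0(z)$, $\lambda(z)$, and $\mathcal N(z)$ by
\begin{align}
\frac{\pi^2}{6}c_0(z)&=\sum_{(a,m)\in H_\ell}\Big\{L(f^{(a)}_m)-\frac12v^{(a)}_m\Big(\log f^{(a)}_m-\sum_{(b,k)\in H_\ell}K^{mk}_{ab}v^{(b)}_k\Big)\Big\},\notag\\
2\pi\ii\,\lambda(z)&=\sum_{a\in I}\Big\{\sum_{m=1}^{\ell_a-1}m\,v^{(a)}_m+\ell_a\big(\log\chi^{(a)}_{\ell_a-1}(x_z)-\log\chi^{(a)}_{\ell_a}(x_z)\big)\Big\}\alpha_a,\notag\\
c_0(z)&=\frac{\ell\dim\mathfrak g}{\ell+h^\vee}-r-24\big(\Delta^z_{\lambda(z)}+\mathcal N(z)\big).\label{eq:DI}
\end{align}
\end{definition}

\begin{theorem}[Conjectured in \cite{KN}]\label{thm:DI}
Let $\Lambda\in\PP_\ell$.

(i) If $\Lambda$ is nondegenerate, then $\lambda(\Lambda)\in\Lambda+\QQ$ and $\mathcal N(\Lambda)\in\Z$.

(ii) For any $\Lambda$, there is a finite set of integers whose distance from $\mathcal N(z)$ tends to $0$ as $z\to\Lambda$ through nondegenerate $z\in\h$.
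\end{theorem}

The conjecture in \cite{KN} asks for (ii) only along real $z$. It does not predict the integer $\mathcal N(\Lambda)$, which depends on the branch conventions, and we do not compute it.

\subsection{Constant solutions}

The next theorem shows that Theorem \ref{thm:DI} applies to every constant solution, without any positivity assumption.

\begin{theorem}\label{thm:all}
For each nondegenerate $\Lambda\in\PP_\ell$, the numbers $Y^{(a)}_m=f^{(a)}_m(\Lambda)/(1-f^{(a)}_m(\Lambda))$ form a constant solution of $\mathbb Y_\ell(X_r)$. Every constant solution arises in this way from exactly $|\PP/\QQ|$ weights.
\end{theorem}

\begin{theorem}[Conjectured in \cite{Ki1,KN,KNS}]\label{thm:qdim}
(i) For every $\Lambda\in\PP_\ell$,
\[
\chi^{(a)}_{\ell_a}(x_\Lambda)=e^{-2\pi\ii(\Lambda_a^\vee|\Lambda)},\qquad
\chi^{(a)}_{\ell_a+m}(x_\Lambda)=0\quad(0<m<t_ah^\vee).
\]

(ii) The quantum dimensions $\mathcal D^{(a)}_m=\chi^{(a)}_m(x_0)$ satisfy $\mathcal D^{(a)}_m=\mathcal D^{(a)}_{\ell_a-m}>0$ for $0\le m\le\ell_a$, and $\mathcal D^{(a)}_m<\mathcal D^{(a)}_{m+1}$ for $0\le m<\lfloor\ell_a/2\rfloor$. In particular, $\Lambda=0$ gives the positive constant solution.
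\end{theorem}

For $\Lambda=0$ we then have $\lambda(0)=0$ and $\frac{\pi^2}{6}c_0(0)=\sum L(Y^{(a)}_m/(1+Y^{(a)}_m))$. Thus the identity of \cite{I1,I2,N} is the statement $\mathcal N(0)=0$. We do not use that identity below.

\subsection{Periodicities and exponents}

The system $\mathbb Y_\ell(X_r)$ splits into two independent parity classes, exchanged by $u\mapsto u+\frac1t$ \cite{I1,I2}. Linearize it at the constant solution given by $\Lambda$. Let $J_\Lambda$ be the shift $u\mapsto u+\frac2t$ on the solutions of the linearized system in one parity class. In the cluster coordinates of \cite{Ke,I1,I2}, this shift is the cluster transformation $\mu$ of \cite{M1}, so $J_0$ is conjugate to the Jacobian matrix studied there. Periodicity gives $J_\Lambda^{tN}=1$. The following theorem determines the eigenvalues.

\begin{theorem}[Conjectured for $\Lambda=0$ in \cite{M1}]\label{thm:exp}
For every nondegenerate $\Lambda\in\PP_\ell$,
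\[
\det(X-J_\Lambda)=\prod_{a\in I}\frac{X^{tN}-1}{X^{d_a}-1}\ \prod_{\alpha\in\Phi}\Big(X^{d_\alpha}-e^{2\pi\ii(\alpha|\Lambda+\rho)/N}\Big)^{-1}.
\]
\end{theorem}

\section{Q-system and twisted Steinberg cross-section}

\subsection{Unfolding}

Let $\mathbf G$ be the simply connected group of type $X_r$ if $t=1$, and of type $A_{2r-1}$, $D_{r+1}$, $E_6$, $D_4$ if $X_r=B_r$, $C_r$, $F_4$, $G_2$, respectively. Fix a pinning, with torus $\mathbf T$, opposite Borel subgroups $\mathbf B^\pm=\mathbf T\mathbf U^\pm$, simple roots $\tilde\alpha_j$, fundamental weights $\omega_j$, and homomorphisms $\phi_j:SL_2\to\mathbf G$. Let $\sigma$ be a pinned automorphism of order $t$. Its orbits on the Dynkin diagram of $\mathbf G$ are identified with the elements of $I$. The orbit $a$ has $d_a$ elements, and each $j\in a$ has $-C_{ab}$ neighbors in an orbit $b\ne a$.

Define an isomorphism $\iota:\h\to(\operatorname{Lie}\mathbf T)^\sigma$ by $\omega_j(\iota x)=(\Lambda^\vee_a|x)$ for $j\in a$. Then $\tilde\alpha_j(\iota x)=(\alpha_a^\vee|x)$. Hence $\exp(\iota x)$ is central if and only if $x\in2\pi\ii\PP$. Put
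\[
e_j(p)=\phi_j\begin{pmatrix}p&-1\\1&0\end{pmatrix}\in \mathbf B^+s_j\mathbf B^+\cap\mathbf B^-s_j\mathbf B^-.
\]
The elements $\bar s_j=e_j(0)$ define the usual lifts $\bar w$ of Weyl group elements, and $\bar w_0^2=\exp(2\pi\ii\,\iota\rho)$.

Choose a bipartition $I=I_0\sqcup I_1$ and representatives $j_a\in a$ such that $j_a$ and $j_b$ are adjacent whenever $a\sim b$. For $k=2n+\varepsilon$ with $\varepsilon\in\{0,1\}$, and for parameters $p_{a,n}$, define
\[
\mathsf J_k=\{\sigma^nj_a\mid a\in I_\varepsilon\},\qquad c_k=\prod_{j\in \mathsf J_k}s_j,\qquad E_k=\prod_{a\in I_\varepsilon}e_{\sigma^nj_a}(p_{a,n}).
\]
The factors in each product commute. We say that $j$ \emph{occurs} at $k$ if $j\in \mathsf J_k$. A vertex $j\in a$ occurs once in every $2d_a$ steps. Put $\hh=th^\vee$.

\begin{lemma}[cf.\ \cite{Sp,FO}]\label{lem:red}
For every $k$, the product $c_kc_{k+1}\cdots c_{k+\hh-1}$ is a reduced expression of $w_0$. In particular, $\mathbf G$ has $r\hh$ roots.
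\end{lemma}

\begin{proof}
For $t=1$ this is \cite[Ch.~V, \S6, Ex.~2]{B}. For $t>1$ the expression has $r\hh/2$ letters, which is the number of positive roots in each of the four cases. The twisted Coxeter element $c_kc_{k+1}\sigma$ has characteristic polynomial $X^{2r-1}+1$, $X^{r+1}+1$, $X^6-X^3+1$, $X^4-X^2+1$, respectively \cite[Section 7]{Sp}. So its $(\hh/2)$th power $c_k\cdots c_{k+\hh-1}\sigma^{\hh/2}$ is $-1$, and the product is $w_0$.
\end{proof}

Consequently, for parameters in any commutative $\C$-algebra,
\begin{align}\label{eq:Uw}
E_k\cdots E_{l-1}\in\mathbf U^+\bar w,\qquad w=c_k\cdots c_{l-1}\qquad(0\le l-k\le\hh).
\end{align}

Until Section 6 we take $p_{a,n}=p_a$ independent of $n$, unless stated otherwise. The elements $g=g(p)=E_0E_1\sigma\in\mathbf G\rtimes\langle\sigma\rangle$, for $p\in\C^r$, form the twisted Steinberg cross-section. Define $\Gamma_k$ ($k\in\Z$) by $\Gamma_0=1$ and $\Gamma_{k+1}=\Gamma_kE_k$. Then
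\begin{align}\label{eq:Gamma}
\Gamma_{k+2}=g\,\Gamma_k\,\sigma^{-1}.
\end{align}

For $x\in\h$ put $\gamma_x=\exp(\iota x/t)\sigma$. Let $\mathcal T=\h/2\pi\ii\QQ^\vee$, which is identified with $\mathbf T/(1-\sigma)\mathbf T$ by $x\mapsto\exp(\iota x/t)$. We use the following known result.

\begin{proposition}[\cite{St1,Mo}; see also {\cite[Section 3]{M2}}]\label{prop:St}
The semisimple part of any element of $\mathbf G\sigma$ is $\mathbf G$-conjugate to $\gamma_x$ for a unique $x\in\mathcal T/W$. The resulting map $\mathbf G\sigma\to\mathcal T/W$ restricts to an isomorphism of varieties on the cross-section.
\end{proposition}

We write $p(x)$ for the parameter corresponding to $x$. Grouping the root spaces of $\mathbf G$ into $\sigma$-orbits gives
\begin{align}\label{eq:Ad}
\det(X-\Ad\gamma_x)=\prod_{a\in I}(X^{d_a}-1)\prod_{\alpha\in\Phi}(X^{d_\alpha}-e^{(\alpha|x)}).
\end{align}
Here $\sigma$ acts trivially on each root space that it preserves, since we never fold $A_{2n}$. Let $\hreg$ be the connected open set where $e^{(\alpha|x)}\ne1$ for all $\alpha\in\Phi$. It contains $x_\Lambda$ for every $\Lambda\in\PP_\ell$. For $x\in\hreg$, the centralizer of $\gamma_x$ in $\mathbf G$ is connected \cite[Theorem 8.1]{St2}, so it is the torus $\exp(\iota\h)$. Hence $g(p(x))$ is conjugate to $\gamma_x$.

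\subsection{Minors}

Let $D_j(M)$ be the diagonal matrix coefficient of $M\in\mathbf G$ at the highest weight vector of the $j$th fundamental representation. It does not change when $M$ is multiplied on either side by $e_{j'}(p)$ with $j'\ne j$. If $M\in\mathbf B^-w\mathbf B^+$, then $D_j(M)\ne0$ if and only if $s_j$ does not appear in a reduced word of $w$.

\begin{lemma}\label{lem:minor}
For arbitrary parameters, if $j$ occurs at $k$ and at $l$, then
\[
D_j(E_kM)D_j(ME_l)=D_j(M)D_j(E_kME_l)+\prod_{j'\sim j}D_{j'}(M).
\]
\end{lemma}

\begin{proof}
We may replace $E_k$, $E_l$ by their factors $e_j(p)$, $e_j(p')$. Let $(m_{ik})$ be the $2\times2$ block of $M$ on the weights $\omega_j$, $\omega_j-\tilde\alpha_j$. Its determinant is $\prod_{j'\sim j}D_{j'}(M)$ by \cite[Theorem 1.17]{FZ}. The claim is the identity
\[
(pm_{11}-m_{21})(p'm_{11}+m_{12})=m_{11}(pp'm_{11}+pm_{12}-p'm_{21}-m_{22})+\det(m_{ik}).\qedhere
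\]
\end{proof}

Let $h\in\mathbf G$ commute with $g=g(p)$. For $j\in a$, define
\begin{align}\label{eq:Qdef}
Q^{(a)}_m\langle p,h\rangle=D_j(\Gamma_k^{-1}h\Gamma_l),
\end{align}
where $m$ is the number of occurrences of $j$ in $[k,l)$, counted negatively in $[l,k)$ if $l<k$. The right side is unchanged when $k$ or $l$ passes a step where $j$ does not occur. By \eqref{eq:Gamma} it is invariant under $(j,k,l)\mapsto(\sigma j,k+2,l+2)$. So it depends only on $(a,m)$. In particular,
\[
Q^{(a)}_m\langle p,h\rangle=D_j(hg^{md_a}\sigma^{-md_a}),\qquad Q^{(a)}_0\langle p,1\rangle=1,\qquad Q^{(a)}_1\langle p,1\rangle=p_a.
\]

\begin{proposition}
The family \eqref{eq:Qdef} satisfies \eqref{eq:Q} for all $m\in\Z$.
\end{proposition}

\begin{proof}
Let $j\in a$ occur at $k$. Apply Lemma \ref{lem:minor} with $l=k+2md_a$ and $M=\Gamma_{k+1}^{-1}h\Gamma_l$. Let $b\sim a$. If $t_b\ge t_a$, then $j$ has one neighbor in $b$, and it occurs $t_bm/t_a$ times in $[k,l)$. Otherwise all $t$ elements of $b$ are neighbors of $j$. They occur in turn, $m$ times in total, so their counts are $\lfloor(m+i)/t\rfloor$ for $0\le i<t$.
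\end{proof}

The relation at $(a,m)$ expresses $Q^{(a)}_{m-1}Q^{(a)}_{m+1}$ through the $Q^{(b)}_k$ with $(k-1)/t_b<m/t_a$. So a solution is determined by its values at $m=0,1$ as long as no zero is met. All inductions on \eqref{eq:Q} below use this order.

\subsection{Zeros and Borel subgroups}

\begin{lemma}\label{lem:zero}
(i) For arbitrary parameters and $j\in a$,
\[
D_j\big((E_k\cdots E_{k+2\hh-1})^{-1}\big)=e^{2\pi\ii(\Lambda_a^\vee|\rho)}.
\]
In particular, this is the value of $Q^{(a)}_{-t_ah^\vee}\langle p,1\rangle$.

(ii) $Q^{(a)}_{-m}\langle p,1\rangle=0$ for $0<m<t_ah^\vee$.
\end{lemma}

\begin{proof}
(i) By \eqref{eq:Uw} the argument lies in $\bar w_0^{-1}\mathbf U^+\bar w_0^{-1}\mathbf U^+=\mathbf U^-\bar w_0^{-2}\mathbf U^+$, and $\bar w_0^4=1$.

(ii) Put $n=2md_a<2\hh$. The value is $D_j(\Gamma_n^{-1})$. If $n\le\hh$, then $\Gamma_n^{-1}\in\bar w^{-1}\mathbf U^+$, where $w=c_0\cdots c_{n-1}$ is reduced and contains $s_j$. If $n>\hh$, put $w=c_0\cdots c_{n-\hh-1}$. Then
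\[
\Gamma_n^{-1}\in\bar w_0^{-1}\mathbf U^+\bar w^{-1}\mathbf U^+\subset\mathbf B^-w_0w^{-1}\mathbf B^+.
\]
By Lemma \ref{lem:red}, $w_0w^{-1}=c_{n-2\hh}\cdots c_{-1}$ is reduced. It contains $s_j$ because $2\hh-n\ge2d_a$.
\end{proof}

\begin{lemma}\label{lem:close}
If $Q^{(a)}_0\langle p,h\rangle\ne0$ and $Q^{(a)}_1\langle p,h\rangle=0$ for all $a$, then $hg^{\hh}$ is central in $\mathbf G$.
\end{lemma}

\begin{proof}
Define $w(k,l)$ by $\Gamma_k^{-1}h\Gamma_l\in\mathbf B^-w(k,l)\mathbf B^+$, and let $\mathbf W_k$ be generated by the $s_j$ with $j\in \mathsf J_k$. Then
\[
w(k,l+1)\in w(k,l)\mathbf W_l\cap\mathbf W_kw(k+1,l+1).
\]
We claim that $w(k,l)=c_k\cdots c_{l-1}$ for $0\le l-k\le\hh$. The hypothesis gives this for $l-k=0,1$. For the induction step put $w=c_{k+1}\cdots c_{l-1}$. Then $w(k,l+1)=c_kwc_l\,e'=e\,c_kwc_l$ with $e\in\mathbf W_k$ and $e'\in\mathbf W_l$, so $ewe'=w$. Since $c_kwc_l$ is reduced, so is $ewe'$. Hence $e=e'=1$, which proves the claim.

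Thus $\Gamma_k^{-1}h\Gamma_{k+\hh}\in\bar w_0\mathbf B^+$ for all $k$. Take $k=\hh$ and multiply on the left by $\Gamma_\hh\in\mathbf U^+\bar w_0$. This gives $h':=hg^\hh=h\Gamma_{2\hh}\in\mathbf B^+$. Take $k=0$ and multiply on the right by $\Gamma_\hh^{-1}\Gamma_{2\hh}\in\mathbf U^+\bar w_0$. This gives $h'\in\mathbf B^-$, so $h'\in\mathbf T$.

Since $h'$ commutes with $g\in\mathbf U^+\bar c_0\bar c_1\sigma$, it is fixed by $c_0c_1\sigma$. The element $c_0c_1$ fixes $\omega_j$ unless $j$ is one of the $j_a$. So $\omega_j(\sigma h')=\omega_j(h')$ for all but one $j$ in each orbit, and hence for all $j$. Therefore $\sigma h'=h'$ and $c_0h'=c_1h'$. The latter gives $\tilde\alpha_{j_a}(h')=1$ for all $a$, and so $h'$ is central.
\end{proof}

\begin{lemma}\label{lem:opp}
Every Borel subgroup of $\mathbf G$ normalized by $g$ is opposite to both $\mathbf B^-$ and $\mathbf B^+$.
\end{lemma}

\begin{proof}
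Write the subgroup as $\kappa\mathbf B^+\kappa^{-1}$ with $\kappa\in\mathbf B^-w\mathbf B^+$. Then $E_0E_1\sigma(\kappa)\in\kappa\mathbf B^+$. Left multiplication by $e_j(p)$ sends a point of $\mathbf B^-w'\mathbf B^+$ to the cell of $s_jw'$ or of $w'$, and the second case requires $s_jw'>w'$. Hence $w=c'\sigma(w)$ for a subword $c'$ of $c_0c_1$, that is, $c'\sigma=w\sigma w^{-1}$.

Suppose that $c'\sigma\mu=\mu$ for a vector $\mu$ in the span of the roots. Then $\sigma\mu-\mu$ is a combination of the $\tilde\alpha_{j_a}$, while its coefficients sum to zero on each orbit. So $\sigma\mu=\mu=c'\mu$. Comparing dimensions of fixed spaces, we see that $c'$ fixes every $\sigma$-fixed vector, including the Weyl vector. Hence $c'=1$. It follows that $\sigma(w)=w$ and $s_{j_a}w>w$ for all $a$, so $w=1$. The same argument applies with $\mathbf B^+$ and $\mathbf B^-$ exchanged.
\end{proof}

\subsection{Deformation of the characters}

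For $x\in\hreg$ and $y\in\h$, write $g(p(x))=\kappa\gamma_x\kappa^{-1}$ with $\kappa\in\mathbf G$, and set
\[
Q^{(a)}_m(x,y)=Q^{(a)}_m\langle p(x),\kappa\exp(\iota y)\kappa^{-1}\rangle\qquad(m\in\Z).
\]
This does not depend on $\kappa$. By \eqref{eq:Ad}, the map $(\kappa,x)\mapsto\kappa\gamma_x\kappa^{-1}$ is a submersion on $\mathbf G\times\hreg$. So $\kappa$ can locally be chosen holomorphic in $x$, and $Q^{(a)}_m(x,y)$ is holomorphic.

\begin{proposition}\label{prop:fam}
(i) There is a finite expansion
\[
Q^{(a)}_m(x,y)=e^{(\Lambda_a^\vee|y)+m(\Lambda_a|x)}\Big(C_a(x)+\sum_{\beta}C^{(a)}_{m,\beta}(x)e^{-(\beta|y)}\Big),\qquad C_a(x)\ne0,
\]
where $\beta$ runs over nonzero sums of simple coroots.

(ii) If $n\in\Z$ and $nx\in2\pi\ii\PP$, then $Q^{(a)}_{m+t_an}(x,y)=e^{n(\Lambda_a^\vee|x)}Q^{(a)}_m(x,y)$.

(iii) $Q^{(a)}_m\langle p(x),1\rangle=\chi^{(a)}_m(x)$ for all $x\in\h$ and $m\ge0$.
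\end{proposition}

\begin{proof}
(i) Decompose the $j$th fundamental representation into weight spaces for $\iota\h$. They are preserved by $\gamma_x^{d_a}$, which acts on the highest one by $e^{(\Lambda_a|x)}$. This gives the expansion with $C_a(x)=D_j(\kappa)D_j(\kappa^{-1})$. Both factors are nonzero by Lemma \ref{lem:opp}, applied to $\kappa\mathbf B^\pm\kappa^{-1}$.

(ii) The element $g^{tn}=\exp(n\iota x)$ is central.

(iii) By triangularity, $(\chi^{(a)}_1)_{a\in I}$ is an isomorphism $\mathcal T/W\to\C^r$. So there is an automorphism $x\mapsto x'$ of $\mathcal T/W$ with $p_a(x')=\chi^{(a)}_1(x)$. The Q-system gives $\chi^{(a)}_m(x)=Q^{(a)}_m\langle p(x'),1\rangle$. It remains to show that $x'=x$ on a nonempty open set.

Put $\xi_a=e^{-(\alpha_a|x)}$ and $\varrho^{(a)}_m=e^{-(\Lambda_a|x)}\chi^{(a)}_{m+1}(x)/\chi^{(a)}_m(x)$. If all earlier ratios have modulus in $[\frac12,2]$, then \eqref{eq:Q} gives
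\[
|\varrho^{(a)}_m/\varrho^{(a)}_{m-1}-1|\le(32|\xi_a|)^m.
\]
By induction, $\varrho^{(a)}_m$ converges uniformly on a small polydisc about $\xi=0$. The limit is $1$, because the normalized characters converge formally. So $\chi^{(a)}_{m+1}(x)/\chi^{(a)}_m(x)\to e^{(\Lambda_a|x)}$ for small $\xi$.

For $x$ in a dense open set, $x'$ has a representative with $\operatorname{Re}(\alpha_b|x')>0$ for all $b$. Then the highest weight line carries the unique eigenvalue of $\gamma_{x'}^{d_a}$ of largest modulus. Since $C_a(x')\ne0$, the same ratio tends to $e^{(\Lambda_a|x')}$. Hence $x'=x$ on a nonempty open set.
\end{proof}

Theorem \ref{thm:qdim}(i) follows from Lemma \ref{lem:zero} and Proposition \ref{prop:fam}(ii), (iii), applied with $x=x_\Lambda$ and $n=N$.

\section{Dilogarithm identities}

In this section $\equiv$ denotes equality modulo $4\pi^2\Z$.

\subsection{Action functional}

The function $F(v)=\Li(1-e^v)$, defined for $-\pi<\operatorname{Im}v\le\pi$, continues to a holomorphic map $\C\setminus2\pi\ii\Z\to\C/4\pi^2\Z$ \cite[Chapter II]{Z}. Indeed, $F'(v)=ve^v/(1-e^v)$ has residues in $2\pi\ii\Z$. If $e^\varphi+e^v=1$, then
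\begin{align}\label{eq:F}
dF(v)=-v\,d\varphi,\qquad F(v+2\pi\ii n)\equiv F(v)-2\pi\ii n\varphi\quad(n\in\Z).
\end{align}
Both formulas follow from Euler's relation
\begin{align}\label{eq:Euler}
F(v)+v\log(1-e^v)\equiv\frac{\pi^2}{6}-\Li(e^v)\qquad(|e^v|<1).
\end{align}

Let $A<B$ be integers, and let $Q$ be a solution of \eqref{eq:Q} with $Q^{(a)}_m\ne0$ for $A\le m/t_a\le B$. Choose arbitrary logarithms $q^{(a)}_m$ of these values. Let $q^{(a)}(s)$ be the piecewise linear function with $q^{(a)}(m/t_a)=q^{(a)}_m$, and put
\begin{gather*}
\q(s)=\sum_aq^{(a)}(s)\alpha_a,\qquad \varphi^{(a)}_m=-(\alpha_a^\vee|\q(m/t_a)),\\
v^{(a)}_m=q^{(a)}_{m-1}-2q^{(a)}_m+q^{(a)}_{m+1}.
\end{gather*}
Then \eqref{eq:Q} reads $e^{\varphi^{(a)}_m}+e^{v^{(a)}_m}=1$ in every type. The derivative $\dot\q$ jumps by $\sum_{m/t_a=s}v^{(a)}_m\alpha_a^\vee$ at $s$. Write $[X]_A^B=X(B-0)-X(A+0)$. For any continuous piecewise linear $\mathbf w:[A,B]\to\h$, we have
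\begin{align}\label{eq:parts}
\int_A^B(\dot\q|\dot{\mathbf w})\,ds=[(\dot\q|\mathbf w)]_A^B-\sum_{A<m/t_a<B}v^{(a)}_m(\alpha_a^\vee|\mathbf w(m/t_a)).
\end{align}
Define the \emph{action}
\[
S_{A,B}=\sum_{A<m/t_a<B}F(v^{(a)}_m)+\frac12\int_A^B(\dot\q|\dot\q)\,ds\ \in\C/4\pi^2\Z.
\]

\begin{lemma}\label{lem:S}
(i) In a holomorphic family of solutions, $dS_{A,B}=[(\dot\q|d\q)]_A^B$.

(ii) If another choice of logarithms replaces $\q$ by $\q+2\pi\ii\mathbf n$, then $\dot{\mathbf n}$ takes values in $\QQ^\vee$, and $S_{A,B}$ changes by $2\pi\ii[(\dot{\mathbf n}|\q)]_A^B$.
\end{lemma}

\begin{proof}
(i) Use \eqref{eq:F}, and \eqref{eq:parts} with $\mathbf w=d\q$.

(ii) We have $\dot{\mathbf n}=\sum_a\nu_a(s)\alpha_a^\vee$, where $\nu_a$ is an integer-valued step function with steps of length $1/t_a$. By \eqref{eq:F}, and by \eqref{eq:parts} with $\q$ and $\mathbf n$ exchanged, the change is
\[
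2\pi\ii[(\dot{\mathbf n}|\q)]_A^B-2\pi^2\int_A^B(\dot{\mathbf n}|\dot{\mathbf n})\,ds.
\]
The integral is an even integer. Indeed, $(\alpha_a^\vee|\alpha_a^\vee)=2t_a$, and $(\alpha_a^\vee|\alpha_b^\vee)=-\max(t_a,t_b)$ for $a\sim b$.
\end{proof}

\subsection{Regularization}

We apply this to $Q(x,y)$. Let $\mathcal U_{A,B}\subset\hreg\times\h$ be the open set where, for $s=A,B$ and all $a$,
\[
Q^{(a)}_{t_as}\ne0\quad\text{and}\quad
\delta_a(s):=\frac{Q^{(a)}_{t_as-1}Q^{(a)}_{t_as+1}}{(Q^{(a)}_{t_as})^2}\quad\text{satisfies}\quad|\delta_a(s)|<1.
\]
On this set put $\psi_a(s)=\log(1-\delta_a(s))$ and $\boldsymbol\epsilon(s)=-\sum_a\psi_a(s)\Lambda_a$. Since $e^{\psi_a(s)}=e^{\varphi^{(a)}_{t_as}}$, we have $\q(s)-\boldsymbol\epsilon(s)\in2\pi\ii\PP$ for $s=A,B$. Wherever $S_{A,B}$ is defined in $\mathcal U_{A,B}$, set
\[
R_{A,B}=S_{A,B}-[(\dot\q|\boldsymbol\epsilon)]_A^B.
\]

\begin{lemma}\label{lem:R}
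(i) $R_{A,B}$ does not depend on the logarithms, and it extends to a holomorphic map $\mathcal U_{A,B}\to\C/4\pi^2\Z$.

(ii) We have $\hreg\times\{0\}\subset\mathcal U_{-h^\vee,0}$, and $R_{-h^\vee,0}(x,0)$ is a constant $R_*$ independent of $x$.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{lem:S}(ii), a change of logarithms adds $2\pi\ii[(\dot{\mathbf n}|\q-\boldsymbol\epsilon)]_A^B$. This lies in $4\pi^2\Z$, because $(\QQ^\vee|\PP)\subset\Z$. By Lemma \ref{lem:S}(i),
\begin{align}\label{eq:dR}
dR_{A,B}=\sum_a\Big\{\psi_a(B)\,d\log\frac{Q^{(a)}_{t_aB}}{Q^{(a)}_{t_aB-1}}+\psi_a(A)\,d\log\frac{Q^{(a)}_{t_aA}}{Q^{(a)}_{t_aA+1}}\Big\}.
\end{align}
Now $\psi_a(s)$ is a holomorphic multiple of $Q^{(a)}_{t_as-1}Q^{(a)}_{t_as+1}$. So the closed form \eqref{eq:dR} is holomorphic on all of $\mathcal U_{A,B}$. By Proposition \ref{prop:fam}(i), $R_{A,B}$ is defined outside a proper analytic subset, whose complement in a small ball is connected. There $R_{A,B}$ differs from a primitive of \eqref{eq:dR} by a constant, so it extends.

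(ii) On $y=0$, Lemma \ref{lem:zero} shows that $Q^{(a)}_0$ and $Q^{(a)}_{-t_ah^\vee}$ are nonzero constants, and that $Q^{(a)}_{-1}$ and $Q^{(a)}_{-t_ah^\vee+1}$ vanish identically. The form \eqref{eq:dR} is a holomorphic combination of the differentials of these functions. Hence it restricts to zero on the connected set $\hreg\times\{0\}$.
\end{proof}

\subsection{A functional identity}

Fix $x\in\hreg$ and an integer $n\ge1$ with $nx\in2\pi\ii\PP$. Let $\mathcal Y$ be the set of $y\in\h$ at which no $Q^{(a)}_m(x,y)$ vanishes. By Proposition \ref{prop:fam}, $\mathcal Y$ is the complement of finitely many hypersurfaces, so it is connected and dense. For $y\in\mathcal Y$ we can choose logarithms with $\q(s+n)=\q(s)+nx$ for all real $s$.

\begin{proposition}\label{prop:per}
For $y\in\mathcal Y$ and any such logarithms,
\[
S_{0,n}+\sum_aF(v^{(a)}_0)\equiv\frac n2(x|x).
\]
\end{proposition}

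\begin{proof}
Two such choices differ by $2\pi\ii\mathbf n$ with $\mathbf n$ periodic. By Lemma \ref{lem:S}(ii), $S_{0,n}$ changes by
\[
2\pi\ii\big(\dot{\mathbf n}(-0)-\dot{\mathbf n}(+0)\,\big|\,\q(0)\big)+2\pi\ii\big(\dot{\mathbf n}(-0)\,\big|\,nx\big).
\]
The second term lies in $4\pi^2\Z$. The first cancels the change of $\sum_aF(v^{(a)}_0)$, by \eqref{eq:F}. Similarly, as $y$ varies, $dS_{0,n}=\sum_av^{(a)}_0d\varphi^{(a)}_0$ cancels $\sum_adF(v^{(a)}_0)$. So the left side is constant on $\mathcal Y$.

Now let $y$ tend to infinity along the ray through $\rho$. By Proposition \ref{prop:fam}(i), we may take
\[
q^{(a)}_m=(\Lambda_a^\vee|y)+m(\Lambda_a|x)+\log C_a(x)+o(1).
\]
Then $v^{(a)}_m\to0$ and $\dot\q\to x$, and the left side tends to $\frac n2(x|x)$.
\end{proof}

\subsection{Evaluation}

By Theorem \ref{thm:qdim}(i), $(x_\Lambda,0)\in\mathcal U_{0,\ell}$ for every $\Lambda\in\PP_\ell$, whether or not $\Lambda$ is nondegenerate.

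\begin{proposition}\label{prop:val}
For every $\Lambda\in\PP_\ell$,
\[
R_{0,\ell}(x_\Lambda,0)\equiv\frac{\pi^2}{6}\Big(\frac{\ell\dim\mathfrak g}{N}-r-\frac{12(\Lambda|\Lambda+2\rho)}{N}\Big).
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:per} with $x=x_\Lambda$, $n=N$, and $y\in\mathcal Y$ small. Cut $[0,N]$ at $\ell$, and replace $S$ by $R$ on both pieces. The boundary terms at $s=\ell$, and those at $s=0$ and $N$, combine into jumps of $\dot\q$. We obtain
\[
\frac N2(x|x)\equiv R_{0,\ell}+R_{\ell,N}+\sum_{s=0,\ell}\sum_a\big\{F(v^{(a)}_{t_as})+v^{(a)}_{t_as}\psi_a(s)\big\}.
\]
By periodicity, $R_{\ell,N}=R_{-h^\vee,0}$. By \eqref{eq:Euler}, each brace equals $\frac{\pi^2}{6}-\Li(\delta_a(s))$, and $\delta_a(s)\to0$ as $y\to0$. Lemma \ref{lem:R} therefore gives
\begin{align}\label{eq:levl}
-\frac{2\pi^2}{N}(\Lambda+\rho|\Lambda+\rho)\equiv R_{0,\ell}(x_\Lambda,0)+R_*+2r\frac{\pi^2}{6}.
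\end{align}

To find $R_*$, repeat the argument with $n=h^\vee$ and $x=-2\pi\ii\rho/h^\vee\in\hreg$. This time there is only one piece and one cut, so
\[
-\frac{2\pi^2}{h^\vee}(\rho|\rho)\equiv R_*+r\frac{\pi^2}{6}.
\]
The strange formula $12(\rho|\rho)=h^\vee\dim\mathfrak g$ gives $R_*\equiv-\frac{\pi^2}{6}(\dim\mathfrak g+r)$. Substituting this in \eqref{eq:levl} and using the strange formula again proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DI}]
Let $z$ be nondegenerate and close to $\Lambda$, and write $\chi^{(a)}_m$ for $\chi^{(a)}_m(x_z)$. Choose the logarithms of these numbers so that
\[
q^{(a)}_0=0,\qquad v^{(a)}_m=\log(1-f^{(a)}_m),\qquad q^{(a)}_{\ell_a}-q^{(a)}_{\ell_a-1}=\log\chi^{(a)}_{\ell_a}-\log\chi^{(a)}_{\ell_a-1}.
\]
Summation by parts gives $\q(\ell)=-2\pi\ii\lambda(z)$. We also have
\[
\q(s)=\frac s\ell\q(\ell)-\sum_{(b,k)\in H_\ell}\Big(\min\Big(s,\frac k{t_b}\Big)-\frac{sk}{\ell_b}\Big)v^{(b)}_k\alpha_b^\vee.
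\]
Together with \eqref{eq:parts}, this yields
\begin{align}\label{eq:SK}
S_{0,\ell}\equiv\sum F(v^{(a)}_m)+\frac12\sum K^{mk}_{ab}v^{(a)}_mv^{(b)}_k-\frac{2\pi^2}{\ell}(\lambda(z)|\lambda(z)).
\end{align}
The first two sums add up to $\frac{\pi^2}{6}c_0(z)$. Since $\boldsymbol\epsilon(0)=0$, we get from \eqref{eq:DI}
\begin{align}\label{eq:N}
\begin{split}
4\pi^2\mathcal N(z)\equiv{}&\frac{\pi^2}{6}\Big(\frac{\ell\dim\mathfrak g}{N}-r-\frac{12(z|z+2\rho)}{N}\Big)-R_{0,\ell}(x_z,0)\\
&+\sum_a\psi_a(\ell)\big(\log\chi^{(a)}_{\ell_a}-\log\chi^{(a)}_{\ell_a-1}\big).
\end{split}
\end{align}

If $z=\Lambda$ is nondegenerate, then $\psi_a(\ell)=0$, and Proposition \ref{prop:val} gives $\mathcal N(\Lambda)\in\Z$. Moreover, $\chi^{(a)}_{\ell_a}=e^{(\Lambda_a^\vee|\q(\ell))}$, so Theorem \ref{thm:qdim}(i) gives $\lambda(\Lambda)\in\Lambda+\QQ$. This proves (i).

For arbitrary $\Lambda$, the first line on the right of \eqref{eq:N} has a holomorphic lift near $\Lambda$ that vanishes at $\Lambda$. The second line tends to $0$ as $z\to\Lambda$. Indeed, $\psi_a(\ell)=O(\chi^{(a)}_{\ell_a-1}\chi^{(a)}_{\ell_a+1})$, we have $\chi^{(a)}_{\ell_a+1}\to0$ and $|\chi^{(a)}_{\ell_a}|\to1$, and $w\log w$ is bounded near $0$. So $\mathcal N(z)$ is an integer plus an error term that tends to $0$.

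Take a small ball about $\Lambda$ in the coordinates $e^{(\Lambda_a|x_z)}$. Partition its nondegenerate points by the signs ($+$, $0$, or $-$) of the real and imaginary parts of the finitely many $\chi^{(a)}_m$, $f^{(a)}_m$, $1-f^{(a)}_m$ involved. The pieces are semialgebraic, so they have finitely many connected components. On each component $\mathcal N(z)$ and the error term are continuous, so the integer is constant. This proves (ii).
\end{proof}

\begin{remark}
For nondegenerate $\Lambda$, we have $S_{0,\ell}=R_{0,\ell}$ for every choice of logarithms. So, by \eqref{eq:SK}, for arbitrary logarithms $v^{(a)}_m=\log(1-f^{(a)}_m(\Lambda))+2\pi\ii n^{(a)}_m$,
\[
\sum F(v^{(a)}_m)+\frac12\sum K^{mk}_{ab}v^{(a)}_mv^{(b)}_k\equiv\frac{\pi^2}{6}\Big(\frac{\ell\dim\mathfrak g}{N}-r-24\Delta^\Lambda_\lambda\Big),
\]
where $\lambda=\lambda(\Lambda)+\sum m\,n^{(a)}_m\alpha_a$. This is \cite[Eq.~(17)]{KN}. For $\ell\ge2$, every $\lambda\in\Lambda+\QQ$ occurs.
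\end{remark}

\section{Constant solutions}

\subsection{Classification}

Put $f=Y/(1+Y)$ and $f^{(a)}_0=f^{(a)}_{\ell_a}=1$. For $u$-independent $Y$, the relations \eqref{eq:Y} become
\begin{align}\label{eq:cY}
\frac{(f^{(a)}_m)^2}{f^{(a)}_{m-1}f^{(a)}_{m+1}}=\prod_{(b,k)\in H_\ell}(1-f^{(b)}_k)^{B^{mk}_{ab}},
\end{align}
where $B^{mk}_{ab}=(\alpha_a^\vee|\alpha_b^\vee)\max\big(0,\frac1{t_a}-\big|\frac m{t_a}-\frac k{t_b}\big|\big)$. On the other hand, take any path $\q$ on $[0,\ell]$ of the form used in Section 4.1, not necessarily coming from a solution. Taking second differences gives
\begin{align}\label{eq:second}
2\varphi^{(a)}_m-\varphi^{(a)}_{m-1}-\varphi^{(a)}_{m+1}=\sum_{(b,k)\in H_\ell}B^{mk}_{ab}v^{(b)}_k\qquad((a,m)\in H_\ell).
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:all}]
If $\Lambda$ is nondegenerate, then $e^{\varphi^{(a)}_0}=e^{\varphi^{(a)}_{\ell_a}}=1$ by Theorem \ref{thm:qdim}(i). So \eqref{eq:second} gives \eqref{eq:cY}.

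Conversely, let $f$ solve \eqref{eq:cY}. For $\xi\in\h$, let $\q$ be the path with $\q(0)=0$, $\dot\q(+0)=\xi$, and $v^{(a)}_m=\log(1-f^{(a)}_m)$. Put $Q^{(a)}_m=e^{q^{(a)}_m}$. Adding $\xi'$ to $\xi$ multiplies $Q^{(a)}_m$ by $e^{m(\Lambda_a|\xi')}$ and $e^{\varphi^{(a)}_1}$ by $e^{-(\alpha_a|\xi')}$. So the conditions $e^{\varphi^{(a)}_1}=f^{(a)}_1$ determine $\xi$ modulo $2\pi\ii\PP^\vee$. They give exactly $|\PP^\vee/\QQ^\vee|=|\PP/\QQ|$ families $Q$, which we call the \emph{lifts} of $f$.

For a lift, \eqref{eq:cY} and \eqref{eq:second} give $e^{\varphi^{(a)}_m}=f^{(a)}_m$ for $0\le m\le\ell_a$. Hence \eqref{eq:Q} holds on $H_\ell$, and $Q^{(a)}_m=Q^{(a)}_m\langle p,1\rangle$ for $0\le m\le\ell_a$, where $p_a=Q^{(a)}_1$. Since $e^{\varphi^{(a)}_{\ell_a}}=1$, the relation at $m=\ell_a$ gives $Q^{(a)}_{\ell_a+1}\langle p,1\rangle=0$. By Lemma \ref{lem:close} with $h=g^{t\ell}$, the element $g^{tN}$ is central. So $g$ is semisimple, and it is conjugate to some $\gamma_x$ with $Nx\in2\pi\ii\PP$.

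By Lemma \ref{lem:opp}, the Borel subgroups normalized by $g$ form a projective variety inside an affine cell, so there are finitely many. Hence the identity component of the centralizer of $\gamma_x$ lies in $\mathbf B^+\cap\mathbf B^-=\mathbf T$. By \eqref{eq:Ad}, $x\in\hreg$. Thus, modulo $W\ltimes2\pi\ii\QQ^\vee$, we have $x=x_\Lambda$ for a unique $\Lambda\in\PP_\ell$. By Proposition \ref{prop:fam}(iii), $Q^{(a)}_m=\chi^{(a)}_m(x_\Lambda)$. So the lifts of $f$ correspond bijectively to the nondegenerate weights giving $f$.
\end{proof}

\subsection{Quantum dimensions}

We may assume that $H_\ell$ is nonempty. There is a positive constant solution. For $\ell\ge2$ see \cite{N,I1,I2}. For $\ell=1$ the system involves only the short simple roots, and it is a system of type $A$ and level $t$. Taking $\xi$ real gives a positive lift $Q^+$. By the preceding proof, $Q^{+(a)}_m=\chi^{(a)}_m(x_{\Lambda^+})$ for some $\Lambda^+\in\PP_\ell$, and $Q^{+(a)}_{\ell_a}=1$ by Theorem \ref{thm:qdim}(i).

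\begin{lemma}\label{lem:max}
Let $Q$ be a complex solution of \eqref{eq:Q} on $H_\ell$ with $Q^{(a)}_0=Q^{(a)}_{\ell_a}=1$. Then $|Q^{(a)}_m|\le Q^{+(a)}_m$ on $H_\ell$. If equality holds at one point of $H_\ell$, then $Q$ is a lift of the positive constant solution.
\end{lemma}

\begin{proof}
Choose $\eta_a>0$ with $\sum_bC_{ab}\eta_b>0$ for all $a$. Let $\mu\ge0$ be minimal such that $|Q^{(a)}_m|\le e^{\mu\eta_a}Q^{+(a)}_m$ everywhere. If $\mu>0$, equality holds at some $(a,m)\in H_\ell$. Compare \eqref{eq:Q} for $Q$ and for $Q^+$ at this point. The modulus of the left side is multiplied by $e^{2\mu\eta_a}$. That of the first term on the right is multiplied by at most this factor, and that of the second by strictly less. This is impossible, so $\mu=0$.

If $|Q^{(a)}_m|=Q^{+(a)}_m$, the same comparison gives equality for every factor in that relation. It also shows that the two terms on the right have the same argument, so $Q$ and $Q^+$ give the same $f^{(a)}_m$. The relations connect all points of $H_\ell$, and the claim follows.
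\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qdim}(ii)]
Let $\chi_\nu$ be the irreducible character of highest weight $\nu$. For $\nu,\Lambda\in\PP_\ell$ we have $|\chi_\nu(x_\Lambda)|\le\chi_\nu(x_0)$. Indeed, $\chi_\nu(x_\Lambda)$ is an eigenvalue of a nonnegative fusion matrix whose Perron--Frobenius eigenvalue is $\chi_\nu(x_0)$; see \cite[Section 2]{L}.

If $\Lambda_b\in\PP_\ell$, then $\chi^{(b)}_1$ is a sum of characters $\chi_\nu$ with $\nu\le\Lambda_b$, hence with $\nu\in\PP_\ell$. So $Q^{+(b)}_1\le\mathcal D^{(b)}_1$. By part (i), Lemma \ref{lem:max} applies to $\mathcal D$, and we get $Q^{+(b)}_1=\mathcal D^{(b)}_1$.

There is such a $b$ with $(b,1)\in H_\ell$. Indeed, every type has a fundamental weight in $\PP_2$, and every nonsimply laced type has one in $\PP_1$ attached to a short simple root. Thus $\mathcal D$ is a lift of the positive solution, that is,
\[
\mathcal D^{(a)}_m=e^{2\pi\ii m(\Lambda_a|\xi')}Q^{+(a)}_m\qquad\text{for some }\xi'\in\PP^\vee.
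\]
The minuscule weights $\Lambda_b$ lie in $\PP_1$, so they satisfy $(\Lambda_b|\xi')\in\Z$. They represent all nonzero classes of $\PP/\QQ$. Hence $\xi'\in\QQ^\vee$ and $\mathcal D=Q^+$.

The Q-system is invariant under $m\mapsto\ell_a-m$. Lemma \ref{lem:max} therefore gives $\mathcal D^{(a)}_{\ell_a-m}\le\mathcal D^{(a)}_m$ for all $m$, and so equality. By \eqref{eq:Q}, the sequence $\mathcal D^{(a)}_m$ is strictly log-concave. Being symmetric, it increases strictly up to the middle.
\end{proof}

\section{Exponents}

Fix a nondegenerate $\Lambda\in\PP_\ell$. Put $p=p(x_\Lambda)$, $g=g(p)$, and $n_\ell=\sum_ad_a(\ell_a-1)$.

\subsection{Linearized T and Y-systems}

Linearize \eqref{eq:T} on $H_\ell$ at $T^{(a)}_m(u)=\chi^{(a)}_m(x_\Lambda)$, keeping $T^{(a)}_0$ and $T^{(a)}_{\ell_a}$ fixed. Use logarithmic variations, and let $\tau$ be the shift $u\mapsto u+\frac1t$. The linearized system has the matrix
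\[
M_T(\tau)=\operatorname{diag}(\tau^{d_a}+\tau^{-d_a})-(1-f)\mathsf A-f\,\mathsf G(\tau).
\]
Here $f=\operatorname{diag}(f^{(a)}_m(\Lambda))$, the matrix $\mathsf A$ joins $(a,m)$ to $(a,m\pm1)$, and $\mathsf G(\tau)=\mathsf G(\tau^{-1})$ records the last product in \eqref{eq:T}. The linearization of \eqref{eq:Y} has the matrix
\[
M_Y(\tau)=\operatorname{diag}(\tau^{d_a}+\tau^{-d_a})-\mathsf A(1-f)-{}^t\mathsf G(\tau)f={}^tM_T(\tau).
\]
In the column $(b,k)$ of $M_T$, the off-diagonal entries involve only powers $\tau^i$ with $|i|<d_b$. So $X^{n_\ell}\det M_T(X)$ is monic of degree $2n_\ell$, with constant term $1$. By the Smith normal form over $\C[\tau^{\pm1}]$, it is the characteristic polynomial of $\tau$ on the solution space of either system.

Both solution spaces split into two parity classes exchanged by $\tau$. Let $\mathcal V$ be one parity class for the linearized T-system. We conclude that
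\begin{align}\label{eq:TY}
\dim\mathcal V=n_\ell,\qquad\det(X-J_\Lambda)=\det(X-\tau^2|_{\mathcal V}).
\end{align}

\subsection{T-system and minors}

Now let the parameters $p_{a,n}$ depend on $n$. Choose integers $\zeta_a$ with $\zeta_b-\zeta_a=\min(d_a,d_b)$ whenever $a\in I_0$, $b\in I_1$, and $a\sim b$. Assign the time $(2n+\zeta_a)/t$ to the factor $e_{\sigma^nj_a}(p_{a,n})$. Successive occurrences of $j\in a$ are then $2/t_a$ apart. Set $T^{(a)}_0(u)=1$ and
\begin{align}\label{eq:Tminor}
T^{(a)}_m(u)=D_j(E_k\cdots E_{l-1}),
\end{align}
where $j\in a$ occurs $m\ge1$ times in $[k,l)$, at times with mean $u$. This defines $T^{(a)}_m(u)$ on the parity class $tu\in\zeta_a+(m-1)d_a+2\Z$. In particular, $T^{(a)}_1((2n+\zeta_a)/t)=p_{a,n}$.

\begin{lemma}
The family \eqref{eq:Tminor} satisfies \eqref{eq:T}.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:minor} to $M=E_{k+1}\cdots E_{l-1}$, where $k$ and $l$ are the first and last of $m+1$ successive occurrences of $j\in a$. Let $u$ be the mean of their times, and let $b\sim a$. By the choice of the $\zeta_a$, the occurrences in $M$ of the neighbors of $j$ in $b$ are equally spaced and symmetric about $u$.

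If $t_b\ge t_a$, there is one such neighbor, and it gives $T^{(b)}_{t_bm/t_a}(u)$. Otherwise there are $m$ occurrences, $2/t$ apart, distributed cyclically among $t$ neighbors. Their counts and mean times are those in $M^{ab}_m(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Take $p_{a,n}=p_a+\epsilon\,\dot p_{a,n}$, where $\epsilon^2=0$ and $\dot p_{a,n}$ is periodic in $n$ with period $tN$. At $\epsilon=0$, the product $E_0\cdots E_{2tN-1}$ is the central element $Z=g^{tN}$. By \eqref{eq:Gamma}, its right logarithmic derivative in $\epsilon$ is
\[
\Theta(\dot p)=\sum_{n=0}^{tN-1}\sum_{a\in I}\dot p_{a,n}\Ad(g)^n\mathsf e_a\in\operatorname{Lie}\mathbf G.
\]
Here, for $a\in I_\varepsilon$, the vector $\mathsf e_a$ is the image of the Chevalley generator of weight $\tilde\alpha_{j_a}$ under the undeformed $\Ad(\Gamma_\varepsilon)$. Since $\Ad(g)^{tN}=1$, the map $\Theta:\C^{rtN}\to\operatorname{Lie}\mathbf G$ intertwines the cyclic shift with $\Ad(g)$.

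Let $\dot p\in\ker\Theta$. Then any $2tN$ consecutive factors $E_k$ have product $Z$. Each $T^{(a)}_{\ell_a}(u)$ is a minor $D_j$ of a product of $2t\ell$ consecutive factors. This product is $Z$ times the inverse of the next $2\hh$ factors. By Lemma \ref{lem:zero}(i), $T^{(a)}_{\ell_a}(u)$ does not depend on $\epsilon$.

Hence \eqref{eq:Tminor} defines a linear map $\ker\Theta\to\mathcal V$. It is injective, since the $T^{(a)}_1(u)$ recover the parameters, and it carries the cyclic shift to $\tau^{\pm2}$. By Lemma \ref{lem:red} and \eqref{eq:TY},
\[
\dim\ker\Theta\ge rtN-\Big(\sum_ad_a+r\hh\Big)=n_\ell=\dim\mathcal V.
\]
So $\ker\Theta\cong\mathcal V$, and $\Theta$ is surjective. The spectra of the cyclic shift on $\C^{rtN}$ and of $\Ad(g)$ are invariant under inversion. Therefore
\[
\det(X-\tau^2|_{\mathcal V})=\frac{(X^{tN}-1)^r}{\det(X-\Ad g)}.
\]
Since $g$ is conjugate to $\gamma_{x_\Lambda}$, the theorem follows from \eqref{eq:Ad} and \eqref{eq:TY}.
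\end{proof}

\begin{thebibliography}{KNS}

\bibitem[B]{B} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres 4, 5 et 6}, Hermann, 1968.

\bibitem[FZ]{FZ} S. Fomin and A. Zelevinsky, Double Bruhat cells and total positivity, J. Amer. Math. Soc. 12 (1999).

\bibitem[FL]{FL} L. Francone and B. Leclerc, An introduction to $(G,c)$-bands, arXiv:2508.19066.

\bibitem[FS]{FS} E. Frenkel and A. Szenes, Thermodynamic Bethe ansatz and dilogarithm identities I, Math. Res. Lett. 2 (1995).

\bibitem[FO]{FO} R. Fujita and S.-j. Oh, Q-data and representation theory of untwisted quantum affine algebras, Comm. Math. Phys. 384 (2021).

\bibitem[G]{G} A.-S. Gleitz, On the KNS conjecture in type $E$, Ann. Comb. 18 (2014).

\bibitem[H]{H} D. Hernandez, The Kirillov--Reshetikhin conjecture and solutions of T-systems, J. Reine Angew. Math. 596 (2006).

\bibitem[I1]{I1} R. Inoue, O. Iyama, B. Keller, A. Kuniba, and T. Nakanishi, Periodicities of T and Y-systems, dilogarithm identities, and cluster algebras I: Type $B_r$, Publ. RIMS 49 (2013).

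\bibitem[I2]{I2} R. Inoue, O. Iyama, B. Keller, A. Kuniba, and T. Nakanishi, Periodicities of T and Y-systems, dilogarithm identities, and cluster algebras II: Types $C_r$, $F_4$, and $G_2$, Publ. RIMS 49 (2013).

\bibitem[Ke]{Ke} B. Keller, The periodicity conjecture for pairs of Dynkin diagrams, Ann. of Math. 177 (2013).

\bibitem[Ki1]{Ki1} A. N. Kirillov, Identities for the Rogers dilogarithm function connected with simple Lie algebras, J. Soviet Math. 47 (1989).

\bibitem[Ki2]{Ki2} A. N. Kirillov, Dilogarithm identities and spectra in conformal field theory, arXiv:hep-th/9211137.

\bibitem[Ki3]{Ki3} A. N. Kirillov, Dilogarithm identities, arXiv:hep-th/9408113.

\bibitem[KN]{KN} A. Kuniba and T. Nakanishi, Spectra in conformal field theories from the Rogers dilogarithm, Mod. Phys. Lett. A 7 (1992), arXiv:hep-th/9206034.

\bibitem[KNS]{KNS} A. Kuniba, T. Nakanishi, and J. Suzuki, T-systems and Y-systems in integrable systems, J. Phys. A 44 (2011), 103001.

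\bibitem[L]{L} C.-h. Lee, Positivity and periodicity of Q-systems in the WZW fusion ring, Adv. Math. 311 (2017).

\bibitem[M1]{M1} Y. Mizuno, Exponents associated with Y-systems and their relationship with $q$-series, SIGMA 16 (2020), 028.

\bibitem[M2]{M2} Y. Mizuno, Rotation fixed points of undecorated braid varieties and fusion rings of affine Lie algebras, arXiv:2610.02034.

\bibitem[Mo]{Mo} S. Mohrdieck, Conjugacy classes of non-connected semisimple algebraic groups, Transform. Groups 8 (2003).

\bibitem[Nj]{Nj} H. Nakajima, $t$-analogs of $q$-characters of Kirillov--Reshetikhin modules of quantum affine algebras, Represent. Theory 7 (2003).

\bibitem[N]{N} T. Nakanishi, Dilogarithm identities for conformal field theories and cluster algebras: simply laced case, Nagoya Math. J. 202 (2011).

\bibitem[Sp]{Sp} T. A. Springer, Regular elements of finite reflection groups, Invent. Math. 25 (1974).

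\bibitem[St1]{St1} R. Steinberg, Regular elements of semisimple algebraic groups, Publ. Math. IH\'ES 25 (1965).

\bibitem[St2]{St2} R. Steinberg, Endomorphisms of linear algebraic groups, Mem. Amer. Math. Soc. 80 (1968).

\bibitem[T]{T} R. Takenaka, Note on exponents associated with Y-systems, SIGMA 21 (2025), 028.

\bibitem[Z]{Z} D. Zagier, The dilogarithm function, in \emph{Frontiers in Number Theory, Physics, and Geometry II}, Springer, 2007, 3--65.

\end{thebibliography}

\end{document}
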